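\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,esint,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\B{{\mathbb B}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\E{{\mathbb E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cD{{\mathcal D}}
\newcommand\cL{{\mathcal L}}
\newcommand\cV{{\mathcal V}}
\newcommand\osc{\operatorname{osc}}

\begin{document}

\begin{center}
{\LARGE \bf A log-normal law for the edges}
\vskip 2mm
{\LARGE \bf of the planar optimal matching}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 6mm

\begin{abstract}
Let $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ be independent and uniform on $[0,1]^2$, let
$\sigma$ be the matching of minimal total length, and set
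$L_i=\sqrt n\,|X_i-Y_{\sigma(i)}|$. By the Ajtai-Koml\'os-Tusn\'ady theorem, the
average of the $L_i$ is of order $\sqrt{\log n}$. We show that almost all edges are
much shorter than the average. Namely, the empirical distribution of
$$
\frac{\log L_i-\frac5{12}\log\log n}{\sqrt{\frac16\log\log n}}
$$
converges to the standard normal law. When the edges are weighted by their length,
the same holds with $\frac7{12}$ in place of $\frac5{12}$, so that a vanishing
proportion of the edges carries asymptotically all the cost. Moreover, for every
$\lambda>0$,
$$
\E\big[L_1^\lambda\big]\gtrsim(\log n)^{\lambda(\lambda+5)/12}.
$$
The proofs follow the slope of the Kantorovich potential through all scales, and
identify it with a diffusion in the unit disc run for a time $\log\log n$.
\end{abstract}

\section{Introduction and main results}\label{S1}

The optimal matching problem asks how far the points of one random sample have to be
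moved in order to cover another one. It is studied in probability theory, statistical
physics and the analysis of algorithms, and the plane is its critical case. Let
$X_1,\ldots,X_n,Y_1,\ldots,Y_n$ be independent and uniform on $[0,1]^2$, and let
$\mu^n$, $\nu^n$ be the empirical measures of the two samples. For $\lambda\geq1$,
their Kantorovich distance is given by
$$
W_\lambda^\lambda(\mu^n,\nu^n)=\min_\sigma\frac1n\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^\lambda,
$$
where $\sigma$ runs over the permutations of $\{1,\ldots,n\}$. The
Ajtai-Koml\'os-Tusn\'ady theorem \cite{AKT84} (see also \cite{T21}) states that
\begin{equation}\label{AKT}
\E\big[W_\lambda^\lambda(\mu^n,\nu^n)\big]\approx\Big(\frac{\log n}{n}\Big)^{\lambda/2}.
\end{equation}
Here and below, $c,C>0$ are constants which may change from line to line and depend
only on fixed exponents such as $\lambda$. We write $A\lesssim B$ for $A\leq CB$, and
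$A\approx B$ if also $B\lesssim A$. The integer $n$ is always assumed to be large.

Much work has been devoted to making \eqref{AKT} exact. For $\lambda=2$, the PDE ansatz
of \cite{CLPS14} was justified by L.~Ambrosio, F.~Stra and D.~Trevisan \cite{AST19},
and their method was carried over to other models, such as the Jacobi model in
\cite{Z19}. Recently, V.~Armegioiu, M.~Goldman, F.~Grotto and D.~Trevisan
\cite{AGGT26} obtained the limit on the torus for every $\lambda\geq1$, in terms of a
martingale control problem and a Monge-Amp\`ere flow (see also \cite{HWWM26}).

These results describe the cost. Concerning the matching itself, one naturally expects
the edges to be of the order of their average. For the quadratic cost in the plane, this
is supported by the description of the optimal map in \cite{AGT19}. In dimension at
least three, it is conjectured in \cite{DMT26} that the optimal matching for any exponent
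$\lambda\geq1$ has all its moments of the optimal order, and such bounds are obtained
in \cite{GKT26} on the torus, up to logarithmic factors, from a regularity theory of
$p$-Laplace type. The original problem of \cite{AKT84}, with $\lambda=1$ in the plane,
is different in that the dimension is critical and the cost is not strictly convex.
As pointed out by A.~Holroyd \cite{H11}, it is not even clear a priori whether a typical
edge is longer than the spacing $n^{-1/2}$. To our knowledge, its order of magnitude
has not been determined.

\bigskip

The purpose of this work is to find the law of the edge lengths in this problem. It
turns out that the preceding expectation is false. Let $\sigma$ minimize
$\sum_i|X_i-Y_{\sigma(i)}|$, set
$$
L_i=\sqrt n\,|X_i-Y_{\sigma(i)}|,\qquad i=1,\ldots,n,
$$
and let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{t1}
For every $x\in\R$, in probability as $n\to\infty$,
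$$
\frac1n\,\#\Big\{i\,;\ \log L_i\leq\tfrac5{12}\log\log n+x\sqrt{\tfrac16\log\log n}\Big\}
\longrightarrow\Phi(x).
$$
\end{theorem}

Thus all but $o(n)$ edges have length $n^{-1/2}(\log n)^{5/12+o(1)}$, whereas the
average length is of order $n^{-1/2}(\log n)^{1/2}$. The next statement identifies the
edges which produce the average.

\begin{theorem}\label{t2}
For every $x\in\R$, in probability as $n\to\infty$,
$$
\frac1{\sum_iL_i}\sum_{i=1}^nL_i\,
\mathbf 1\Big\{\log L_i\leq\tfrac7{12}\log\log n+x\sqrt{\tfrac16\log\log n}\Big\}
\longrightarrow\Phi(x).
$$
\end{theorem}

In particular, a proportion $(\log n)^{-1/12+o(1)}$ of the edges carries a proportion
$1-o(1)$ of the total length.

\begin{theorem}\label{t3}
For every $\lambda>0$,
$$
\E\Big[\frac1n\sum_{i=1}^nL_i^\lambda\Big]\gtrsim(\log n)^{\frac\lambda2+\frac{\lambda(\lambda-1)}{12}}.
$$
\end{theorem}

By comparison with \eqref{AKT}, the shortest matching is therefore not within a
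constant factor of the optimum for any cost exponent $\lambda>1$, and the planar analogue
of the conjecture of \cite{DMT26} fails. We expect the exponent in Theorem~\ref{t3} to
be sharp, but we do not prove the corresponding upper bound for $\lambda\neq1$.

Let us explain informally where these numbers come from. Dilate the square so that the
points have density one, and let $u$ be the $1$-Lipschitz Kantorovich potential. If $u$
has average slope $p$ at a scale $\ell$, its oscillations at the smaller scales gain an
energy $g(p)\sqrt{(\log\ell)/\pi}$ per unit area, where $g$ solves
\begin{equation}\label{MA}
g^2\det D^2g=1\ \text{ for }|p|<1,\qquad g=0\ \text{ for }|p|=1.
\end{equation}
When zooming in on a random point, the slope evolves as a diffusion in the unit disc,
for which time is measured by $-\log\log\ell$. It has a time $\log\log n$ to approach
the unit circle, near which $1-|p|$ is a geometric Brownian motion. At the smallest
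scale, the edges have length about $(1-|p|)^{-1/4}$.

Equation \eqref{MA} is the Legendre transform of the self-similar flow of
\cite{AGGT26} for $\lambda=1$, and the picture of a martingale indexed by scales is also
found there. However, the leading order of the cost only sees a bounded interval of the
diffusion time. Theorems~\ref{t1}--\ref{t3} depend on all the remaining time, during
which the problem degenerates. We therefore need energy asymptotics with a relative
error which is uniform up to the unit circle (Theorem~\ref{tG}), and a way to apply them
to the actual optimizer on longer and longer parallelograms, which depend on the sample.
A comparable intermittency, driven by a geometric Brownian motion, was found by
P.~Morfe, F.~Otto and C.~Wagner \cite{MOW} for a critical drift-diffusion equation. We
also use the Lipschitz truncation of \cite{AF84}, and the principle, going back to
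\cite{D85}, that a Lipschitz function is almost affine at most scales.

The paper is organized as follows. Section~\ref{S2} presents the function $g$, the
associated frames and the cell problem. Sections~\ref{S3} and~\ref{S4} contain the
fluctuation bounds and the energy estimates. In Section~\ref{S5}, they are applied to the
Kantorovich potential. Theorems~\ref{t1} and~\ref{t2} are proved in Section~\ref{S6},
and Theorem~\ref{t3} in Section~\ref{S7}.

\section{Monge-Amp\`ere profile, frames and properties of the cell problem}\label{S2}

Denote by $\B$ the closed unit disc. For $|p|<1$, write $\rho=|p|$ and $s=1-\rho$.

\begin{lemma}[The profile]\label{lg}
Equation \eqref{MA} has a radial solution $g$, continuous on $\B$, which is smooth and
positive with $D^2g<0$ in the interior. As a function of $\rho\geq\frac12$, it satisfies
$|g^{(i)}|\approx s^{3/4-i}$ for $i\leq2$, $|g^{(i)}|\lesssim s^{3/4-i}$ for $i=3,4$,
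and $g|g'|^3=3\rho+O(g)$.
\end{lemma}

\begin{proof}
For $g(p)=G(|p|^2)$, the equation follows from
$G'(x)=-\frac12(\int_0^1G(zx)^{-2}dz)^{1/2}$. Picard iteration gives a smooth local
solution with $G(0)=1$. It continues as a solution of $g^2g'g''=\rho$ as long as it is
positive. Being concave and decreasing, it vanishes at a finite radius $R$, and we
replace it by $g(R\,\cdot)/R$. Next, $(|g'|^3)'=3\rho\,(1/g)'$. Hence $g|g'|^3\to3$ as
$\rho\to1$, so that $g\approx s^{3/4}$, and
$$
|g'|^3=\frac{3\rho}g-3\int_0^\rho\frac1g=\frac{3\rho}g+O(1).
$$
The other bounds follow by differentiating $g''=\rho/(g^2g')$.
\end{proof}

Introduce the diffusion operator and its carr\'e du champ
$$
\cL\varphi=\frac g4\,\mathrm{tr}\big((-D^2g)^{-1}D^2\varphi\big),\qquad
\Gamma(\varphi,\psi)=\frac g4\,\nabla\varphi\cdot(-D^2g)^{-1}\nabla\psi,
$$
together with the functions
$$
F(p)=g(p)-p\cdot\nabla g(p)\approx s^{-1/4},\qquad\omega=2\,\Gamma(F,F)/F^2.
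$$
We have $\nabla F=-D^2g\,p$, and by \eqref{MA},
$$
\mathrm{tr}\big((-D^2g)^{-1}D^2F\big)=2+p\cdot\nabla\log\det D^2g=2F/g.
$$
Together with Lemma~\ref{lg}, this gives
\begin{equation}\label{gen}
\cL g=-\frac g2,\qquad\cL F=\frac F2,\qquad\Gamma(F,g)\leq0,\qquad
\omega=\frac{\rho^3}{2g|g'|F^2}=\frac16+O(g).
\end{equation}

We now attach a frame to each slope $p$. For $q\in\R^2$, let $q_\parallel$ and $q_\perp$
be its components along $\mathbf d=(1,1)/\sqrt2$ and $\mathbf d^\perp=(-1,1)/\sqrt2$. Let
$R_p$ be the rotation taking $\mathbf d$ to $p/|p|$, with $R_0=I$, and set
\begin{align*}
T_p&=\big(-g(p)D^2g(p)\big)^{1/2}R_p,&\pi_p(q)&=p+g(p)\,(T_p^{\top})^{-1}q,\\
K_p&=\pi_p^{-1}(\B),&g_p&=g\circ\pi_p/g(p).
\end{align*}
Then $\det T_p=1$, $T_0=I$, $g_p(0)=1$, $D^2g_p(0)=-I$, and
\begin{equation}\label{frame}
\tfrac14\Delta(\varphi\circ\pi_p)(0)=\cL\varphi(p),\qquad
F(p)|z_\parallel|\lesssim|T_pz|\lesssim F(p)|z|.
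\end{equation}
Put $\beta(z)=\min(|z|^2,|z|)$. There exists $c_0\in(0,1)$ such that the following
properties hold uniformly in $|p|<1$.

\medskip
(SM) Smoothness: $2c_0\B\subset K_p$. On $c_0\B$, the functions $\log g_p$ and
$\log(F\circ\pi_p/F(p))$ are bounded in $C^3$, and $D^2g_p\leq-\frac12I$.

\smallskip
(OS) One-sided bounds: $q_1\leq C$, $q_2\leq C$ and $q_\perp^2\lesssim1+|q|$ for $q\in K_p$.

\smallskip
(SC) Strict concavity: let $\hat g_p\geq g_p$ be the infimum of the tangent planes of
$g_p$ at the points of $c_0\B$. For $|b|\leq c_0/2$ and $q\in K_p$,
$$
\hat g_p(q)\leq g_p(b)+\nabla g_p(b)\cdot(q-b)-c\,\beta(q-b).
$$

(CF) Change of frame: if $p'=\pi_p(q)$ and $|p'|<1$, then $K_p-q=g_p(q)MK_{p'}$ with
$\det M=1$. If $|q|\leq c_0$, the matrix $T_p^{-1}T_{p'}$ is bounded.

\medskip
To check these properties, note that by Lemma~\ref{lg},
$$
\frac{1-|\pi_p(q)|^2}{1-|p|^2}=1-A_1q_\parallel-A_2q_\parallel^2-A_3q_\perp^2,
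\qquad A_1\approx\rho,\quad A_2\approx s,\quad A_3\approx1.
$$
Thus $K_p$ is bounded for $\rho\leq\frac12$, and lies in
$\{q_\parallel+cq_\perp^2\leq C\}$ otherwise. This gives (OS). Near the circle, $\log g$
and $\log F$ are functions of $1-|p|^2$ whose $i$-th derivatives are $O(s^{-i})$,
$1\leq i\leq3$, and (SM) follows. The concave function $\hat g_p$ equals $g_p$ on $c_0\B$.
Hence (SC) holds for $|q-b|\leq c_0/2$, and extends along the rays from $b$ by
concavity. Finally, in (CF) we have $M=T_p^\top(T_{p'}^\top)^{-1}$, and the product of
$T_p^{-1}T_{p'}$ with its transpose is $-g_p(q)D^2g_p(q)$.

In the sequel, all squares have sides parallel to the axes, and $\nabla v\in K$ means
that $v$ is Lipschitz with gradient in $K$ almost everywhere. For a square $S$, write
$$
v_S=\fint_Sv,\qquad q_S=q_S(v)=\fint_S\nabla v .
$$
If $\nabla v\in K_p$, then by (OS) the function $v(y)-C(y_1+y_2)$ is non-increasing in
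each coordinate. Moreover $|\nabla v|\leq C-\partial_1v-\partial_2v$, so that
\begin{equation}\label{L1}
\fint_S\big(|\nabla v|+|\partial_\perp v|^2\big)\lesssim1+|q_S|.
\end{equation}

\medskip

We turn to the cell problem. Consider two independent Poisson processes of intensity one
on $\R^2$, whose points are called red and blue. Let $\xi$ be the signed measure with
mass $+1$ at the blue points and $-1$ at the red ones. We use the following form of the
concentration inequality of \cite[Proposition~3.1]{W00}. Suppose that adding a point at
$y$ changes a functional $Z$ by at most $f(y)$, where $\|f\|_2\leq\Lambda$ and
$\|f\|_\infty\leq\Lambda/r$ with $r\geq1$. Then
\begin{equation}\label{conc}
\PP\big(|Z-\E Z|>\Lambda x\big)\leq2\exp\big(-c\min(x^2,rx)\big),\qquad x>0.
\end{equation}
This applies to $Z=\sup_v|S|^{-1}\int_Sv\,d\xi$ if $S$ has side $r$ and the supremum is
over a family of functions bounded by $\Lambda r$.

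Let $\chi$ be a bounded random field which is a translation-equivariant function of $\xi$.
There is a number $\gamma$, called its gain, such that
$\E\int f\chi\,d\xi=\gamma\int f$ for all bounded $f$ with compact support. For a compact
convex set $K\ni0$, a number $R>0$ and a square $Q$, define
\begin{align*}
\cG(K,R)&=\sup\big\{\text{gain of }\chi\,;\ \nabla\chi\in K,\ |\chi|\leq R\big\},\\
\cD(K,Q)&=\sup\Big\{\frac1{|Q|}\int v\,d\xi\,;\ \nabla v\in K,\ v=0\text{ outside }Q\Big\}.
\end{align*}
The quantity $\cG(K,R)\in[0,2R]$ is non-decreasing and $1$-homogeneous in $(K,R)$. It is
unchanged when $K$ is replaced by $MK$ with $\det M=1$, since such maps preserve the law
of $\xi$. Hence by (CF),
\begin{equation}\label{scal}
\cG(K_p-q,R)=g_p(q)\,\cG\big(K_{\pi_p(q)},R/g_p(q)\big).
\end{equation}

\begin{lemma}[Averaging over translations]\label{lav}
Let $\cV$ be a family of functions on a square $S$ with $\nabla v\in K$ and $|v|\leq R$.
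Assume that $\int_{\partial S}(\sup_\cV v-\inf_\cV v)\leq\varepsilon|S|$. Then for every
$v_0\in\cV$,
$$
\E\Big[\sup_{v\in\cV}\frac1{|S|}\int_Sv\,d\xi\Big]\leq\cG\big(K-q_S(v_0)+\varepsilon\B,R\big).
$$
\end{lemma}

\begin{proof}
By separability we may assume that $\cV$ is finite. For $z\in\R^2$, let $v^z$ be the first
element of $\cV$ which maximizes $\int_{S+z}v(y-z)\,d\xi(y)$, and put
$$
\chi(y)=\frac1{|S|}\int(\mathbf 1_Sv^z)(y-z)\,dz .
$$
This field is equivariant and bounded by $R$. By Fubini's theorem and stationarity, its
gain is the expectation to be estimated. With $\mathbf n$ the outer normal, its
distributional gradient is
$$
\nabla\chi(y)=\fint_S(\nabla v^{y-x})(x)\,dx-\frac1{|S|}\int_{\partial S}v^{y-x}(x)\,\mathbf n(x)\,dx .
$$
The first average belongs to $K$. The boundary term is within $\varepsilon$ of
$|S|^{-1}\int_{\partial S}v_0\mathbf n=q_S(v_0)$.
\end{proof}

Let $K=K_p-q$ with $|q|\leq c_0$, let $Q$ have side $\ell\geq1$, and let $\delta>0$ be
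small. Then
\begin{equation}\label{GD}
(1-C\delta)\,\cG(K,\delta^2\ell)\leq\E\,\cD(K,Q)\leq\cG(K,C\ell),
\qquad\mathrm{Var}\,\cD(K,Q)\lesssim1 .
\end{equation}
Indeed, by (OS) the functions in the definition of $\cD$ are bounded by $C\ell$, so that
the last two bounds follow from Lemma~\ref{lav} and \eqref{conc}. For the first one,
multiply $\chi$ by $\min(1,\mathrm{dist}(\cdot,Q^c)/\delta\ell)$. The product has its
gradient in $K+\delta\B\subset(1+C\delta)K$.

\section{Fluctuation bounds}\label{S3}

In this section and the next one, $k$ is a large real number and $1\leq m\leq k/2$ is an
integer. All estimates are uniform in $|p|<1$. We set
$$
\ell=2^k,\qquad r=2^{k-m},\qquad t=\frac mk,\qquad\delta=k^{-1/4},\qquad
a=a_k=\sqrt{\frac{\log\ell}\pi}.
$$
The square $Q=[0,\ell]^2$ is divided into $4^m$ cells $S$ of side $r$, and
$\langle\cdot\rangle$ denotes the average over the cells. With
$\bar\xi=\sum_S\mathbf 1_S\,\xi(S)/|S|$, we have
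\begin{equation}\label{split}
\frac1{|Q|}\int_Qv\,d\xi=\Big\langle\frac1{|S|}\int_S(v-v_S)\,d\xi\Big\rangle+\fint_Qv\,\bar\xi .
\end{equation}
The two terms are treated in turn. Write $G^+(k)=\sup_p\cG(K_p,2^k)$ and
$G^-(k)=\inf_p\cG(K_p,2^k)$.

\begin{lemma}[Fluctuations inside a cell]\label{lsmall}
There are random variables $V_S\geq0$, depending only on the points in $S$, with
$$
\PP(V_S>Ck^{1/8}+x)\leq2\exp\big(-c\min(x^2,rx)\big)
$$
and the following property. If $A\geq G^+(k-m+\log_2k)$, $\nabla v\in K_p$ and
$\Lambda_S:=1+r^{-1}\osc_Sv\leq4^k$, then
$$
\frac1{|S|}\int_S(v-v_S)\,d\xi\leq A\,\hat g_p(q_S)+C\Lambda_S(\delta A+V_S).
$$
\end{lemma}

\begin{proof}
We may assume $v_S=0$. We sort the functions $v$ into classes. First record the power of
two $\Lambda\in[\Lambda_S,2\Lambda_S)$. Then record, with precision $\delta\Lambda r$, the
values of $v-C(y_1+y_2)$ at $\lceil1/\delta\rceil+1$ equally spaced points of each side of
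$S$, including the corners. Since this function is monotone on each side, there are at
most $\exp(C/\delta)$ classes. For the same reason, each class $\cV$ satisfies the
assumption of Lemma~\ref{lav} with $R=\Lambda r$ and $\varepsilon=C\delta\Lambda$. Let
$$
Z_\cV=\sup_{v\in\cV}\frac1{|S|}\int_Sv\,d\xi,\qquad V_S=\max_\cV\frac{|Z_\cV-\E Z_\cV|}\Lambda .
$$
The tail bound follows from \eqref{conc} and a union bound.

It remains to estimate $\E Z_\cV$. Let $v\in\cV$, $q=q_S(v)$ and $\eta=C\delta\Lambda$,
with $C\geq1$ so large that $\varepsilon\B\subset\eta K_p$. Then
$K_p-q+\varepsilon\B\subset(1+\eta)(K_p-q')$ with $q'=q/(1+\eta)$. By concavity,
$\gamma:=(1+\eta)g_p(q')\geq\eta$. Hence $\Lambda r/\gamma\leq kr$, and Lemma~\ref{lav}
and \eqref{scal} yield
$$
\E Z_\cV\leq\gamma\,\cG\big(K_{\pi_p(q')},\Lambda r/\gamma\big)\leq\gamma A .
$$
For every tangent plane $l$ of $g_p$, we have $\gamma\leq(1+\eta)l(q')=l(q)+\eta\,l(0)$.
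Therefore $\gamma\leq\hat g_p(q)+C\eta$, which concludes the proof.
\end{proof}

For the second term of \eqref{split} we solve a Poisson equation, as in \cite{AST19}. Let
$\kappa(z)=-z/(2\pi|z|^2)$ and $j=\kappa*\bar\xi$. Then $j=\nabla h$ with
$-\Delta h=\bar\xi$, and we normalize $h(0)=0$. For $y\in Q$, let $o(y)$ be the
oscillation of $j$ on the disc of center $y$ and radius $2r$.

\begin{lemma}[The linear flux]\label{lflux}
For every fixed $\nu\geq2$, every $y\in Q$ and every cell $S$,
$$
\E|j(y)|^\nu\lesssim m^{\nu/2},\quad\E\,o(y)^\nu\lesssim1,\quad
\E\sup_Sh^2\lesssim\ell^2,\quad
\E\Big|\fint_Qj\otimes j-\frac{ta^2}2I\Big|^2\lesssim1 .
$$
\end{lemma}

\begin{proof}
We measure lengths in units of $r$. Then $j(y)=\sum_S\kappa_S(y)\zeta_S$, where
$\kappa_S(y)=\int_S\kappa(y-z)dz$, and the $\zeta_S=\xi(S)/r$ are independent and
centered, with variance $2$ and bounded moments. As $\sum_S|\kappa_S(y)|^2\lesssim m$, the
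first bound follows from \eqref{conc}.

The cells within distance $10$ of $y$ contribute to $o(y)$ at most $C$ times the largest of
their $|\zeta_S|$. The contribution of the other cells to $\nabla j$ is harmonic on the
disc of radius $4$ around $y$, where its coefficients are bounded in $\ell^2$. The mean
value property gives the second bound. The third one follows from the first two and from
$\int_Q\log^2(|y-z|/|z|)\,dz\lesssim|Q|$.

Finally, comparing sums with integrals,
$$
\E\,j(y)\otimes j(y)=2\sum_S\kappa_S(y)\otimes\kappa_S(y)
=\frac{m\log2}{2\pi}I+O\Big(\log\frac{2^{m+1}}{\mathrm{dist}(y,\partial Q)}\Big).
$$
The main term is $\frac12ta^2I$, and the error has bounded average over $Q$. Moreover,
$\fint_Qj\otimes j$ is a quadratic form in the $\zeta_S$ with coefficients
$O(4^{-m}\log(2^{m+2}/(1+\mathrm{dist}(S,S'))))$. Their squares have bounded sum, so
that its variance is bounded.
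\end{proof}

From now on, fix $\alpha\in(0,\frac1{10}]$ and assume that
\begin{equation}\label{range}
k^{-\alpha}\leq t\leq2k^{-\alpha}.
\end{equation}
In particular $k^{-1/8}\leq t^{6/5}$. Set $H=at^{2/5}$. Let $\mathcal M$ be the sum of the
Hardy-Littlewood maximal operator and of the uncentered one-dimensional maximal operator
in the direction $\mathbf d^\perp$. Call a cell \emph{ordinary} if
$\mathcal M(|j|\mathbf 1_Q)\leq H$ at all its points, and \emph{exceptional} otherwise.
Note that $|j|\leq H$ on ordinary cells. Let $j^*(y)$ be the supremum of $|j|\mathbf 1_Q$
within distance $2r$ of $y$. Then $\mathcal Mj^*>H$ on the whole of each exceptional cell.
By the maximal theorem and Lemma~\ref{lflux}, for $\nu=\nu(\alpha)$ large enough,
\begin{equation}\label{exc}
\E\,\langle\mathbf 1_{\{S\text{ exceptional}\}}\rangle\lesssim(\sqrt m/H)^\nu\lesssim t^{\nu/10}\lesssim k^{-11}.
\end{equation}

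The sets $K_p$ are not uniformly bounded, so that $\nabla v$ may concentrate on the
exceptional cells. We deal with this by truncating the component of the flux in the
direction where $K_p$ is longest.

\begin{lemma}[The truncated flux]\label{ltrunc}
With probability $1-O(1/k)$, we have $|j|\leq k^4$ on $Q$, and there is a field
$\tilde\jmath$ on $Q$, equal to $j$ on the ordinary cells, such that
$$
-\mathrm{div}\,\tilde\jmath=\bar\xi,\qquad|\tilde\jmath_\parallel|\leq H+2,\qquad|\tilde\jmath|\lesssim k^4 .
$$
\end{lemma}

\begin{proof}
Lengths are again in units of $r$. Let $\Sigma$ be the sector of opening $k^{-4}$ around
$\mathbf d^\perp$, let $\kappa'(z)=-k^4\mathbf 1_\Sigma(z)\,z/|z|^2$, and put
$j'=\kappa'*\bar\xi$. Since $-\mathrm{div}\,\kappa'$ is the Dirac mass at $0$, we have
$-\mathrm{div}\,j'=\bar\xi$. Note that $|\kappa'_\parallel(z)|\leq\mathbf 1_\Sigma(z)/|z|$.
Estimate the kernel in $L^1$ for $|z|\leq1$ and in $L^2$ for $1<|z|<2^{m+1}$. This shows
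that the coefficients of $j'(y)$ and of $j'_\parallel(y)$ in the variables $\zeta_S$ have
$\ell^2$ norms $O(k^{5/2})$ and $O(k^{-3/2})$ respectively.

Apply \eqref{conc} with $x=k$ to every $\zeta_S$, and to $j$, $j'$, $j'_\parallel$ at
every point of a grid of mesh $2^{-k}$. A translation by $\varepsilon\leq1$ changes the
kernels by $O(k^5\sqrt\varepsilon)$ in $L^1(Q)$. Hence, outside an event of probability
$\exp(-ck^2)$, we have $|j|,|j'|\leq k^4$ and $|j'_\parallel|\leq1$ everywhere on $Q$.

The field $j-j'$ is continuous and divergence-free. Thus $j-j'=\nabla^\perp\psi$ for a
function $\psi$ of class $C^1$, where
$\nabla^\perp\psi=(\partial_\perp\psi)\mathbf d-(\partial_\parallel\psi)\mathbf d^\perp$. Define
$$
\tilde\psi(y)=\min\big\{\psi(y')+(H+1)|y-y'|\,;\ y'\in Q,\ y'_\parallel=y_\parallel\big\}.
$$
Then $|\partial_\perp\tilde\psi|\leq H+1$. The endpoints of the chord over which we minimize
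are Lipschitz functions of $y$, so that $\tilde\psi$ is $Ck^4$-Lipschitz. Since
$|\partial_\perp\psi|\leq|j|+1$, we have $\tilde\psi=\psi$ on the ordinary cells. Take
$\tilde\jmath=j'+\nabla^\perp\tilde\psi$.
\end{proof}

\section{Energy estimates}\label{S4}

We now compare the energies at the scales $\ell$ and $r$, still assuming \eqref{range}.
The upper bound has a negative remainder, which will later determine the slopes of all
almost maximizers.

\begin{proposition}[Upper bound and stability]\label{pup}
Let $A\geq\max(a/2,G^+(k-m+\log_2k))$. On an event of probability $1-O(k^{-1/8})$,
depending only on the points in $Q$, there are vectors $b_S$ with
\begin{equation}\label{b}
|b_S|\leq2t^{2/5},\qquad\langle b_S\otimes b_S\rangle=\frac{ta^2}{2A^2}I+O(t^{6/5}),
\end{equation}
such that every $v$ vanishing outside $Q$ with $\nabla v\in K_p$ satisfies
$$
\frac1{|Q|}\int v\,d\xi\leq A+\frac{ta^2}{2A}+CAt^{6/5}-cA\,\big\langle\beta(q_S-b_S)\big\rangle .
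$$
The constants do not depend on $A$.
\end{proposition}

\begin{proof}
By Section~\ref{S3} and Markov's inequality, the following holds with the stated
probability. The conclusion of Lemma~\ref{ltrunc} is valid, the proportion of exceptional
cells is at most $k^{-10}$, and
$$
\langle V_S\rangle\leq k^{1/4},\quad\max_SV_S\leq H,\quad
\langle(\osc_Sj)^2\rangle\leq k^{1/8},\quad
\Big|\fint_Qj\otimes j-\frac{ta^2}2I\Big|\leq k^{1/8}.
$$
For the maximum over the $4^m$ cells, we used that $H^2\approx mt^{-1/5}$. Let
$b_S=A^{-1}\fint_Sj$ on ordinary cells and $b_S=0$ on exceptional ones. The mean square of
$j-Ab_S$ over $Q$ is $O(k^{1/8})$, and \eqref{b} follows.

The last term of \eqref{split} equals $\fint_Q\nabla v\cdot\tilde\jmath$. By \eqref{L1},
$$
\fint_S\nabla v\cdot\tilde\jmath-A\,b_S\cdot q_S\lesssim
\begin{cases}(1+|q_S|)\osc_Sj,&S\text{ ordinary},\\
(1+|q_S|)H+k^8,&S\text{ exceptional},\end{cases}
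$$
where we used $k^4|\partial_\perp v|\leq|\partial_\perp v|^2+k^8$. To the first term of
\eqref{split} we apply Lemma~\ref{lsmall}, recalling that $|v|\lesssim\ell$. On $S$, the
monotone function $v-C(y_1+y_2)$ lies between its averages on two diagonal neighbours of
$S$. By the Poincar\'e inequality on the tripled square $3S$ and \eqref{L1},
$$
\Lambda_S\lesssim\sum_{S'\subset3S\cap Q}(1+|q_{S'}|).
$$
Collecting the errors, we obtain
$$
\frac1{|Q|}\int v\,d\xi\leq A\,\big\langle\hat g_p(q_S)+b_S\cdot q_S\big\rangle
+\big\langle U_S(1+|q_S|)\big\rangle+C,
$$
with weights $U_S\geq0$ such that $\langle U_S\rangle\lesssim\delta A$ and
$\max_SU_S\lesssim At^{2/5}$.

For small $b$, we have $\nabla g_p(b)=\nabla g_p(0)-b+O(|b|^2)$. Hence (SC) and Taylor's
formula give
$$
\hat g_p(q)+b\cdot q\leq1+\nabla g_p(0)\cdot q+\tfrac12|b|^2+C|b|^3-c\,\beta(q-b),
$$
after absorbing the term $C|b|^2|q-b|$ in the last two. We average this inequality, using
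$\langle q_S\rangle=0$ and \eqref{b}. Finally $1+|q_S|\leq3+\beta(q_S-b_S)$, so that
$$
\big\langle U_S(1+|q_S|)\big\rangle\lesssim\delta A+At^{2/5}\big\langle\beta(q_S-b_S)\big\rangle .
$$
The last term is absorbed for large $k$, and the proposition follows.
\end{proof}

\begin{proposition}[Lower bound]\label{plow}
If $0\leq A\leq\min(a,G^-(k-m-\log_2k))$, then
$$
\E\,\cD(K_p,Q)\geq A\Big(1-\frac t2\Big)+ta-Cat^{6/5}.
$$
\end{proposition}

\begin{proof}
For $y,y'\in Q$, the quotient $|h(y)-h(y')|/|y-y'|$ is at most $C$ times the sum of the
values of $\mathcal M(|j|\mathbf 1_Q)$ at $y$ and $y'$. Hence $h$ coincides on the ordinary
cells with a $CH$-Lipschitz function $\tilde h$. Let $d=t^{2/5}\mathrm{dist}(\cdot,Q^c)$ and
$$
w=\max\big(-d,\min(\tilde h/a,d)\big).
$$
Then $w$ vanishes outside $Q$ and $|\nabla w|\lesssim t^{2/5}$. Call a cell $S$ regular if
it is ordinary, $|h|\leq ad$ on $S$, and $\osc_Sj\leq\delta a$. On regular cells,
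$\nabla w=j/a$. The expected proportion of the other cells is $O(\delta)$. Indeed, those
within $\delta\ell$ of $\partial Q$ have proportion $O(\delta)$, while elsewhere
$ad\gtrsim k^{1/5}\ell$, and we apply \eqref{exc}, Lemma~\ref{lflux} and Chebyshev's
inequality.

The function $w$ depends only on the numbers of points of each colour in the cells. Given
these numbers, the first term of \eqref{split} for $w$ has mean zero. Therefore, by
Lemma~\ref{lflux} and the Cauchy-Schwarz inequality on the irregular cells,
\begin{equation}\label{w}
\E\,\frac1{|Q|}\int w\,d\xi=\E\fint_Q\nabla w\cdot j\geq ta-Ca\sqrt\delta,
\qquad\E\fint_Q|\nabla w|^2\leq t+C\delta .
\end{equation}

On a regular cell, choose $z_S\in\delta\Z^2$ with $|\nabla w-z_S|\leq2\delta$ on $S$, and a
maximizer $\chi_S$ for $\cD(K_p-z_S,S)$. By (SM) and convexity, the function
$v=w+(1-C\delta)\sum_S\chi_S$, where the sum is over regular cells, has its gradient in
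$K_p$. There are $O(\delta^{-2})$ possible values of $z_S$. So \eqref{GD} and \eqref{scal}
give
$$
\cD(K_p-z_S,S)\geq(1-C\delta)A\,g_p(z_S)-V_S',
$$
where $V_S'\geq0$ and $\E V_S'\lesssim1/\delta\lesssim\delta a$. Since $\int\nabla w=0$,
Taylor's formula and \eqref{w} yield
$$
\E\,\big\langle\mathbf 1_{\{S\text{ regular}\}}\,g_p(z_S)\big\rangle
\geq\E\fint_Qg_p(\nabla w)-C\delta\geq1-\frac t2-Ct^{6/5}.
$$
It remains to add the contributions of $w$ and of the $\chi_S$.
\end{proof}

\begin{theorem}[Uniform energy asymptotics]\label{tG}
Uniformly in $|p|<1$,
$$
\cG(K_p,2^k)=a_k\big(1+O(k^{-1/50})\big).
$$
Consequently, if $|q|\leq c_0$ and $Q'$ is a square with side in $[2^{k-1},2^k]$,
\begin{equation}\label{ED}
\E\,\cD(K_p-q,Q')=a_k\,g_p(q)\big(1+O(k^{-1/50})\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $\varepsilon_k=Mk^{-1/50}$. We show that, for $M$ large enough and all $k\geq1$,
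$$
a_k(1-\varepsilon_k)\leq G^-(k)\leq G^+(k)\leq a_k(1+\varepsilon_k).
$$
As $0\leq G^\pm(k)\leq2^{k+1}$, this holds on any given bounded interval once $M$ is large.
It is thus enough to deduce each inequality at a large level $k_2$ from the same inequality
at some level $k_1\leq k_2-1$, where ``large'' does not depend on $M$. We use
$\alpha=\frac1{10}$ and $m=\lceil k^{9/10}\rceil$, so that $t^{1/5}\approx k^{-1/50}$.

For the upper bound, choose $k$ with $k_2=k-\frac12\log_2k$, and let $k_1=k-m+\log_2k$.
Then $a_{k_1}/a=1-\frac t2+O(t^2)$, $a_{k_2}/a=1+O(t^2)$ and
$\varepsilon_{k_1}\leq(1+\frac t{40})\varepsilon_{k_2}$. Proposition~\ref{pup} with
$A=a_{k_1}(1+\varepsilon_{k_1})$ bounds the median of $\cD(K_p,Q)$. By \eqref{GD}, it also
bounds its mean, and we get
$$
\frac{G^+(k_2)}{a_{k_2}}\leq1+\Big(1-\frac t3\Big)\varepsilon_{k_2}+C(1+\varepsilon_{k_2})t^{6/5}
\leq1+\varepsilon_{k_2}.
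$$
For the lower bound, let $k_2=k+C$ and $k_1=k-m-\log_2k$. The same three relations hold,
and we may assume $\varepsilon_{k_2}\leq1$. Proposition~\ref{plow} with
$A=a_{k_1}(1-\varepsilon_{k_1})_+$ and \eqref{GD} give
$$
\frac{G^-(k_2)}{a_{k_2}}\geq(1-t)(1-\varepsilon_{k_1})+t-Ct^{6/5}\geq1-\varepsilon_{k_2}.
$$
Finally, \eqref{ED} follows from \eqref{scal} and \eqref{GD}.
\end{proof}

\section{Renormalization estimates}\label{S5}

We return to the matching problem. From now on $\alpha=10^{-4}$, and at level $k$ we write
$\theta=k^{-2\alpha}$. Let $k_0=\log_2\sqrt n$, and let $k_*=k_*(n)\to\infty$ be any
sequence with $k_*\leq\log\log\log n$.

We first couple the sample with $\xi$. Take red and blue Poisson processes of intensity one
on $\R^2\times\R_+$, call the last coordinate the mark, and build $\xi$ from the points with
mark at most $1$. The $n$ red and the $n$ blue points of $[0,\sqrt n]^2$ with the smallest
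marks are distributed as the $\sqrt nX_i$ and the $\sqrt nY_i$. Let $\xi'$ be their signed
measure. Call a point \emph{optional} if its mark is within $k_0^{1/10}/\sqrt n$ of $1$. With
probability tending to one, $\xi$ and $\xi'$ differ on $[0,\sqrt n]^2$ only by optional
points. We assume this to be the case whenever the matching is considered.

The edges are the matched segments, oriented from red to blue, and their lengths are the
$L_i$. By Kantorovich duality, there is a $1$-Lipschitz function $u$ on $\R^2$ which increases
at unit speed along every edge. It maximizes $\int u\,d\xi'$, and the maximum is $\sum_iL_i$.

A \emph{box} of level $k\in(k_*/2,k_0]$ and slope $p$ is a parallelogram
$P=z+T_pQ\subset[0,\sqrt n]^2$, where $Q=[0,\ell]^2$ and $\ell=2^k$. We describe it in the
coordinate $y\in Q$. Since $\det T_p=1$, the law of $\xi$ is unchanged. The function
$$
v(y)=\frac{u(z+T_py)-p\cdot T_py}{g(p)}
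$$
satisfies $\nabla v\in K_p$. The box is \emph{flat} if $\osc_Qv\leq\theta^2\ell$. Flatness
will be obtained from the next lemma.

\begin{lemma}[From average slopes to flatness]\label{lflat}
Let $\eta>0$ be small, $|q|\leq1$ and $\nabla v\in K_p$. Divide a square $S$ of side $r$ into
equal squares $S'$ of side at most $\eta^4r$. If the average of $|q_{S'}-q|$ is at most
$\eta^3$, then $v(y)-q\cdot y$ has oscillation $O(\eta r)$ on
$\{y\in S\,;\ \mathrm{dist}(y,\partial S)\geq2\eta r\}$.
\end{lemma}

\begin{proof}
Take $r=1$ and $w=v-q\cdot y$. By \eqref{L1}, $\int_S|\nabla w|\lesssim1$. Let $\bar w$ be
the convolution of $w$ with a smooth probability density of scale $\eta$ supported in
$[-\eta,\eta]^2$. Replacing this density by a constant on each $S'$, we find
$|\nabla\bar w|\lesssim\eta^{-2}\eta^3+\eta^{-3}\eta^4\lesssim\eta$. By (OS),
$$
\bar w\big(y+(\eta,\eta)\big)-C\eta\leq w(y)\leq\bar w\big(y-(\eta,\eta)\big)+C\eta,
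$$
and the claim follows.
\end{proof}

The boxes on which $u$ is flat depend on the whole sample. We therefore define good boxes
without reference to $u$, in a way which provides for all possible changes of slope.

Let $P$ have level $k>k_*$ and slope $p$. Let $m$ satisfy \eqref{range}, let $S$ be one of the
$4^m$ cells, and let $q\in\theta^3\Z^2$ with $|q|\leq c_0$. Put
$$
k'=k-m-\tfrac1{20}\log_2k,
$$
and tile the plane, in a fixed way, by translates of $T_{\pi_p(q)}[0,2^{k'}]^2$. The
\emph{candidates} for $(S,q)$ are the tiles which, in the coordinate $y$, lie in the square
concentric with $S$ of side $(1-k^{-1/20})r$. They are boxes of level $k'$ and slope
$\pi_p(q)$. By (CF), their diameter in this coordinate is $O(k^{-1/20}r)$. So there are
$\approx k^{1/10}$ of them, and they cover all but a proportion $O(k^{-1/20})$ of $S$.

For any box, let $Q'$ be the square concentric with $Q$ of side $(1-2\theta)\ell$, and let
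$$
q^\circ=-\sqrt\theta\;T_p^\top p/F(p),
$$
so that $|q^\circ|\lesssim\sqrt\theta$ by \eqref{frame}. By induction on the level, call the box
\emph{good} if the following conditions hold.

\medskip
(G1) It contains at most $k^{1/5}\ell$ optional points. For $q\in\{0,q^\circ\}$, both
$\cD(K_p-q,Q)$ and $\cD(K_p-q,Q')$ are within $\theta a$ of $a\,g_p(q)$.

\smallskip
(G2) If $k\leq k_*$, it contains no optional point, $Q'$ contains at least $(1-5\theta)|Q|$ red
points of $\xi$, and $|y_\parallel-y'_\parallel|\geq\ell^{-4}$ for any two points $y,y'$ of $\xi$
in $Q$.

\smallskip
(G3) If $k>k_*$, more than half of the integers $m$ satisfying \eqref{range} have the following
two properties. First, the event of Proposition~\ref{pup} occurs for $A=G^+(k-m+\log_2k)$.
Second, all but a proportion $\theta$ of the cells are \emph{safe}. Here $S$ is safe if, for
every $q$, all but a proportion $\theta$ of the candidates for $(S,q)$ are good.

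\begin{lemma}[Probability of a good box]\label{lgood}
A given box of level $k$ is good with probability at least $1-k^{-1/20}$.
\end{lemma}

\begin{proof}
The mean number of optional points is $4k_0^{1/10}2^{-k_0}\ell^2\leq4k^{1/10}\ell$. With
\eqref{GD} and \eqref{ED}, this shows that (G1) fails with probability $O(k^{-1/10})$. First
and second moment bounds show that (G2) fails with probability $O(1/k)$.

Goodness depends only on the marked points in the box. Hence the candidates for a fixed
$(S,q)$ are good independently, each with probability at least $1-\theta/2$ by induction. By
Hoeffding's inequality, a cell is unsafe with probability at most
$C\theta^{-6}\exp(-c\theta^2k^{1/10})$. Proposition~\ref{pup} applies since $A\geq a/2$ by
Theorem~\ref{tG}. By Markov's inequality, a given $m$ thus fails with probability
$O(k^{-1/8})$, and then so does (G3). None of these constants depends on the induction, and
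$Ck^{-1/10}\leq k^{-1/20}$ for large $k$.
\end{proof}

\begin{lemma}[The initial box]\label{ltop}
With probability tending to one, the box $[0,\sqrt n]^2$ of level $k_0$ and slope $0$ is good
and flat, and
\begin{equation}\label{total}
\sum_{i=1}^nL_i=\big(1+O(k_0^{-1/50})\big)\,g(0)\,a_{k_0}\,n .
\end{equation}
\end{lemma}

As $a_{k_0}^2=(\log n)/2\pi$, the number $g(0)$ is the limiting constant of \cite{AGGT26}.

\begin{proof}
Write $k=k_0$. All statements below hold with probability tending to one, starting with
goodness. Here $v=u/g(0)$ is $C$-Lipschitz, and we normalize $v(0)=0$. For functions bounded by
$C\ell$, replacing $\xi'$ by $\xi$ changes the integral by $O(k^{1/5}|Q|)$. By the maximality
of $u$, \eqref{GD} and \eqref{ED},
$$
\frac1{|Q|}\int v\,d\xi'\geq a(1-Ck^{-1/50}).
$$
Now use \eqref{split} with $m=\lceil\frac14\log_2k\rceil$. Its last term is at most
$C\ell\langle|\xi(S)|\rangle/r^2$, which has mean $O(k^{1/4})$. To the first term we apply
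Lemma~\ref{lsmall} with $\Lambda_S\lesssim1$, Theorem~\ref{tG}, and (SC) with $b=0$. As
$\nabla g_0(0)=0$, this gives
$$
\frac1{|Q|}\int v\,d\xi'\leq a\big(1+Ck^{-1/50}-c\langle\beta(q_S)\rangle\big).
$$
We obtain \eqref{total} and $\langle|q_S|\rangle\lesssim k^{-1/100}$. Since $v$ is
$C$-Lipschitz, Lemma~\ref{lflat} yields $\osc_Qv\lesssim k^{-1/300}\ell$. Hence the box is flat.
\end{proof}

\begin{lemma}[The matching in a flat box]\label{lcomp}
Let $P$ be a good flat box of level $k$ and slope $p$.

{\rm(i)} There is a function $f$ vanishing outside $Q$, with $\nabla f\in K_p$, such that
$\nabla v=(1+C\theta)\nabla f$ on $Q'$ and $|Q|^{-1}\int f\,d\xi\geq(1-O(\theta))\,a$.

{\rm(ii)} The edges which meet $z+T_pQ'$ lie in the interior of $P$. Their total length is at
least $(1-C\sqrt\theta)\,a_kF(p)|P|$.
\end{lemma}

\begin{proof}
The support function of $K_p$ is
$$
N(e)=\frac{|T_pe|-p\cdot T_pe}{g(p)}\geq2c_0|e| .
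$$
Along a piece of an edge with displacement $e$ in the coordinate $y$, the function $v$ increases
by exactly $N(e)$. By flatness, a piece contained in $Q$ has $|e|\lesssim\theta^2\ell$. This
proves the first claim of (ii).

Add a constant to $v$ so that $|v|\leq\theta^2\ell$ on $Q$. Put
$d=\theta\,\mathrm{dist}(\cdot,Q')$ and
$$
\tilde f=(v-d)_+-(-v-d)_+\quad\text{on }Q.
$$
This function equals $v$ on $Q'$ and vanishes on $\partial Q$, and we extend it by zero. Its
gradient lies in $K_p+\theta\B\subset(1+C\theta)K_p$, and we set $f=\tilde f/(1+C\theta)$. Since
$\theta<2c_0$, the function $\tilde f$ is non-decreasing along every edge. Let $e$ run over the
displacements of the intersections of the edges with $Q'$. Summing increments along the edges,
we obtain
$$
\sum_eN(e)\leq\int\tilde f\,d\xi',\qquad\int w\,d\xi'\leq\sum_e\big(N(e)-q\cdot e\big)
$$
whenever $w$ vanishes outside $Q'$ and $\nabla w\in K_p-q$. By (G1), we may replace $\xi'$ by $\xi$
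at a cost $O(k^{1/5}|Q|)$. Taking $q=0$ and using (G1) again, we get (i). In the same way,
$$
\sum_eN(e)\leq(1+C\theta)\,a|Q|,\qquad
\sum_e\big(N(e)-q^\circ\cdot e\big)\geq\big(g_p(q^\circ)-C\theta\big)\,a|Q| .
$$
Let $\mu=\sqrt\theta\,g(p)/F(p)$. Then $\pi_p(q^\circ)=(1-\mu)p$, and
$$
N(e)-q^\circ\cdot e=(1-\mu)N(e)+\frac{\sqrt\theta}{F(p)}|T_pe|,\qquad
g_p(q^\circ)=1-\mu+\sqrt\theta+O(\theta).
$$
Subtracting, we find $\sqrt\theta\sum_e|T_pe|\geq(\sqrt\theta-C\theta)\,aF(p)|Q|$, which
completes (ii).
\end{proof}

The next statement is the main step. It shows that the slope moves, on average over a box,
according to the generator $\cL$.

\begin{proposition}[One renormalization step]\label{pstep}
Let $P$ be a good flat box of level $k>k_*$ and slope $p$. There are a level $k'$, with
$\tau:=\log(k/k')\approx k^{-\alpha}$, and good flat boxes $P_i\subset P$ of level $k'$, with
disjoint interiors and slopes $\pi_p(q_i)$, $|q_i|\leq c_0$, such that for every
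$\phi\in C^3(c_0\B)$,
\begin{equation}\label{step}
\sum_i\frac{|P_i|}{|P|}\,\phi(q_i)=\phi(0)+\frac\tau4\Delta\phi(0)+O\big(\tau^{21/20}\|\phi\|_{C^3}\big).
\end{equation}
\end{proposition}

\begin{proof}
We first choose the scale. For $m\geq0$, let $E_m$ be the average of $g_p(q_S(v))$ over the
partition of $Q$ into $4^m$ cells. By concavity, $E_m$ is non-increasing. It is non-negative, and
$E_0\lesssim1$ by flatness. With $m'=\lceil\log_2k\rceil$, we thus have
$\sum_m(E_m-E_{m+m'})\lesssim\log k$. As \eqref{range} allows about $k^{1-\alpha}$ values, there
is an $m$ with the two properties of (G3) such that
$$
E_m-E_{m+m'}\leq k^{-3/4}.
$$
Fix this $m$ and the corresponding $k'$. Note that $\tau=t+O(t^2)$ and $\theta\leq t^2$.

Define the gap of a cell $S$ as $g_p(q_S(v))$ minus the average of $g_p(q_{S'}(v))$ over its
$4^{m'}$ subsquares $S'$. Gaps are non-negative, so that all but a proportion $k^{-1/4}$ of the
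cells have a gap at most $k^{-1/2}$. If moreover $|q_S(v)|\leq c_0/2$, then by (SC) the average
of $|q_{S'}(v)-q_S(v)|$ is $O(k^{-1/4})$. Lemma~\ref{lflat} then applies with
$\eta=Ck^{-1/12}$. Let $q$ be a point of $\theta^3\Z^2$ nearest to $q_S(v)$. On each candidate for
$(S,q)$,
$$
\osc\,(v-q\cdot y)\lesssim(k^{-1/30}+\theta^3)\,2^{k'}.
$$
The function attached to the candidate is $(v-q\cdot y)/g_p(q)$, up to a constant and a change of
coordinate. Therefore all these candidates are flat.

We next find the distribution of the slopes. Let $f$ be given by Lemma~\ref{lcomp}, and write
$z_S=q_S(f)$. By Theorem~\ref{tG}, the constant $A$ in (G3) satisfies $A=a(1-\frac t2+O(t^2))$, so
that $A+ta^2/2A=a(1+O(t^2))$. Comparing Proposition~\ref{pup} with Lemma~\ref{lcomp}~(i), we obtain
$$
\big\langle\beta(z_S-b_S)\big\rangle\lesssim t^{6/5}.
$$
Let $\iota_S$ be the indicator of $\{|z_S|\leq t^{1/20}\}$. If $\iota_S=0$, then
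$\beta(z_S-b_S)\gtrsim t^{1/10}(1+|z_S|)$. If $\iota_S=1$, then $\beta(z_S-b_S)=|z_S-b_S|^2$. From
$\langle z_S\rangle=0$, \eqref{b} and the Cauchy-Schwarz inequality, we deduce that
$$
\langle\iota_S\rangle=1+O(t^{11/10}),\quad\langle\iota_Sz_S\rangle=O(t^{11/10}),\quad
\langle\iota_S\,z_S\otimes z_S\rangle=\frac t2I+O(t^{11/10}).
$$
In particular $\langle\iota_S|z_S|^3\rangle\lesssim t^{21/20}$. By Taylor's formula,
$\langle\iota_S\phi(z_S)\rangle$ is equal to the right-hand side of \eqref{step}.

Keep the cells $S\subset Q'$ with $\iota_S=1$ which are safe and have a gap at most $k^{-1/2}$. Let
the $P_i$ be the good candidates for $(S,q)$ in these cells, with $q$ as above. They are flat. They
cover the cells with $\iota_S=1$ up to an area $O(\theta|Q|)$, and $|q-z_S|\lesssim\theta$. Since
$\theta\leq t^2$, this proves \eqref{step}.
\end{proof}

\section{Proofs of Theorems~\ref{t1} and~\ref{t2}}\label{S6}

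Fix a configuration for which the conclusions of Lemma~\ref{ltop} hold. All estimates in this
section are uniform over such configurations. Starting from $[0,\sqrt n]^2$, apply
Proposition~\ref{pstep} repeatedly until the level is at most $k_*$. This produces a finite tree of
good flat boxes, whose leaves have disjoint interiors. Along a branch with successive time steps
$\tau_i$, ending in a leaf of level $k$,
\begin{equation}\label{time}
\sum_i\tau_i=\log\frac{k_0}k=\log\log n+O(k_*),\qquad
\sum_i\tau_i^{21/20}\lesssim\int_{k_*/2}^\infty\frac{dx}{x^{1+\alpha/20}}=o(1).
\end{equation}

Given $\lambda\geq0$, choose a branch at random as follows. From a box $P$ with slope $p$, go to its
child $P'$ with slope $p'$ with probability
$$
\frac1{Z(P)}\,\frac{|P'|}{|P|}\Big(\frac{F(p')}{F(p)}\Big)^\lambda,
$$
where $Z(P)$ is the normalization. Denote by $\QQ_\lambda$ and $\E_\lambda$ the law of the branch and
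the corresponding expectation. Let $p_i$ and $Z_i$ be the successive slopes and normalizations, and
let $D_i=\log F(p_{i+1})-\log F(p_i)$.

Apply \eqref{step} to $\phi=\varphi\circ\pi_p$, where $\varphi$ is $(F/F(p))^\lambda$ times one of
the functions $1$, $\log(F/F(p))$, $\log^2(F/F(p))$ and $g/g(p)$. By (SM), these $\phi$ are bounded in
$C^3$. Write $\omega_i=\omega(p_i)$, and let $\mathcal F_i$ be generated by the first $i$ steps. By
\eqref{gen} and \eqref{frame}, as long as no leaf has been reached,
\begin{align}
\log Z_i&=\tau_i\Big(\frac\lambda2+\frac{\lambda(\lambda-1)}2\,\omega_i\Big)+O(\tau_i^{21/20}),\label{Z}\\
\E_\lambda[D_i\,|\,\mathcal F_i]&=\tau_i\Big(\frac12+\Big(\lambda-\frac12\Big)\omega_i\Big)+O(\tau_i^{21/20}),\label{drift}\\
\E_\lambda[D_i^2\,|\,\mathcal F_i]&=\tau_i\,\omega_i+O(\tau_i^{21/20}),\label{var}\\
\E_\lambda[g(p_{i+1})\,|\,\mathcal F_i]&\leq\Big(1-\frac{\tau_i}3\Big)g(p_i).\label{lyap}
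\end{align}
Summing \eqref{lyap} gives $\E_\lambda\sum_i\tau_ig(p_i)\leq3g(0)$. Hence by \eqref{gen},
\begin{equation}\label{om}
\E_\lambda\sum_i\tau_i\Big|\omega_i-\frac16\Big|\lesssim1 .
\end{equation}
By \eqref{time}, \eqref{drift} and \eqref{var}, up to errors which are $O(k_*)$ in
$L^1(\QQ_\lambda)$, the conditional means of the $D_i$ add up to
$(\frac5{12}+\frac\lambda6)\log\log n$, and their conditional variances add up to
$\frac16\log\log n$. The $D_i$ are uniformly bounded. The central limit theorem for martingale
arrays \cite[Section~3.2]{HH80} then shows that, if $p$ is the slope of the leaf,
\begin{equation}\label{clt}
\frac{\log F(p)-(\frac5{12}+\frac\lambda6)\log\log n}{\sqrt{\frac16\log\log n}}
\end{equation}
converges under $\QQ_\lambda$ to the standard normal law.

It remains to pass from leaves to edges. For a leaf $P=z+T_pQ$ of level $k$, let $I(P)$ be the set of
indices of the edges which meet $z+T_pQ'$. By Lemma~\ref{lcomp}~(ii), these sets are disjoint. By (G2),
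the displacement $e$ of such an edge satisfies $\ell^{-4}\leq|e_\parallel|\leq|e|\leq2\ell$. Hence by
\eqref{frame},
\begin{equation}\label{edge}
|\log L_i-\log F(p)|\lesssim k_*,\qquad i\in I(P).
\end{equation}
Moreover, (G2) and Lemma~\ref{lcomp}~(ii) give
\begin{equation}\label{mass}
\#I(P)\geq(1-o(1))|P|,\qquad\sum_{i\in I(P)}L_i\geq(1-o(1))\,a_kF(p)|P| .
\end{equation}
On the other hand, as $F(0)=g(0)$, the probability of the leaf is
\begin{equation}\label{Q}
\QQ_\lambda(P)=\frac{|P|}n\Big(\frac{F(p)}{g(0)}\Big)^\lambda\prod_iZ_i^{-1}.
\end{equation}
For $\lambda\in\{0,1\}$, \eqref{time} and \eqref{Z} show that
$\prod_iZ_i=(1+o(1))(a_{k_0}/a_k)^\lambda$. Together with \eqref{total} and \eqref{mass}, we conclude
that, uniformly over the leaves,
$$
\frac{\sum_{i\in I(P)}L_i^\lambda}{\sum_{i=1}^nL_i^\lambda}\geq(1-o(1))\,\QQ_\lambda(P),
\qquad\lambda\in\{0,1\}.
$$
Therefore an index $i$, chosen with probability proportional to $L_i^\lambda$, can be coupled with a
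leaf $P$ of law $\QQ_\lambda$ in such a way that $i\in I(P)$ with probability $1-o(1)$. By \eqref{edge},
and since $k_*=o(\sqrt{\log\log n})$, we may replace $F(p)$ by $L_i$ in \eqref{clt}. The configurations
under consideration have probability tending to one. The choice $\lambda=0$ thus gives
Theorem~\ref{t1}, and $\lambda=1$ gives Theorem~\ref{t2}.\qed

\section{Proof of Theorem~\ref{t3}}\label{S7}

Let $\lambda>0$, and keep the setting of Section~\ref{S6}. By \eqref{edge}, \eqref{mass} and \eqref{Q},
$$
\frac1n\sum_{i=1}^nL_i^\lambda\geq\exp(-Ck_*)\sum_{\text{leaves }P}\frac{|P|}n\Big(\frac{F(p)}{g(0)}\Big)^\lambda
=\exp(-Ck_*)\,\E_\lambda\Big[\prod_iZ_i\Big].
$$
By \eqref{time}, \eqref{Z} and \eqref{om},
$$
\E_\lambda\Big[\sum_i\log Z_i\Big]=\Big(\frac\lambda2+\frac{\lambda(\lambda-1)}{12}\Big)\log\log n+O(k_*).
$$
We apply Jensen's inequality, and then integrate over the configurations of Lemma~\ref{ltop}. For large
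$n$, this yields
$$
(\log n)^{-\frac\lambda2-\frac{\lambda(\lambda-1)}{12}}\;\E\Big[\frac1n\sum_{i=1}^nL_i^\lambda\Big]\geq\exp(-Ck_*).
$$
The left-hand side does not depend on $k_*$, which may tend to infinity arbitrarily slowly. Hence it
cannot tend to zero along a subsequence, and Theorem~\ref{t3} follows.\qed

\end{document}
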